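# Minimax Estimation of Manifolds from Data with Unknown, Non-Vanishing Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** Measurements that follow a low-dimensional structure rarely lie on it, and their noise does not shrink as more of them are collected. We consider the estimation of a compact $d$-dimensional $C^k$ submanifold of $\mathbb R^D$, $k\ge3$, from $n$ samples perturbed in the normal directions by noise of a fixed, sufficiently small size $\sigma$. The noise law is unknown, symmetric and non-degenerate. It may be anisotropic or singular, and it may vary in a Lipschitz manner along the manifold. We prove that the minimax Hausdorff rate is $n^{-1/2}$ for $d\le3$, $n^{-1/2}\log n$ for $d=4$, and $(\log n/n)^{k/(2k+d-4)}$ for $d\ge5$. In every dimension this is faster than nonparametric regression. We also find the minimax rates for tangent spaces and for the projection onto the manifold, all with their exact dependence on $\sigma$. When the data density is instead an unknown decreasing function of the distance to the manifold, we show that the regression rate is the minimax rate.

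## 1. Introduction

Manifolds are a standard model for high-dimensional data with few degrees of freedom. Before such a model can be used, the manifold has to be located from samples that only lie near it. A basic question is whether more samples can compensate for noise of a fixed size, and how quickly.

Most guarantees require the noise level $\sigma$ to vanish as the sample size $n$ grows. Sober and Levin [16] and Aamari and Levrard [1] approximate $C^k$ manifolds by local polynomials. The model in [1] allows any centered noise in the normal spaces, but its upper bound $(\log n/n)^{k/d}\vee\sigma$ stalls at $\sigma$. Puchkin and Spokoiny [14] reach $\sigma\lesssim n^{-2/(3d+8)}$ by iteratively refining their neighborhoods. Recent fitting methods for Gaussian noise [13, 18] have errors governed by $\sigma^2$.

For fixed $\sigma$, the known results use a specific noise law or converge logarithmically. Genovese et al. [10] treat $C^2$ manifolds with uniform normal noise. Logarithmic rates are obtained for additive Gaussian noise in [9, 11], and for unknown additive noise with independent components in [5]. Aizenbud and Sober [2] assume that the data are uniform in a tube around the manifold. They estimate a point of the manifold and its tangent space at the regression rates $n^{-k/(2k+d)}$ and $n^{-(k-1)/(2k+d)}$, up to logarithms. They ask for an extension to general noise and to the whole manifold. They also ask how manifold estimation could be easier than regression, whose optimal rates are due to Stone [17].

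In this paper we address these questions in two models, neither of which specifies the noise law. In the first, the normal noise is symmetric. We show that the minimax rate is the regression rate *with $d$ replaced by $d-4$*, so curves, surfaces and three-dimensional manifolds are recovered at the parametric rate. To our knowledge, even consistency was not known in this generality. The second model contains that of [2]: the density is an unknown decreasing function of the distance to the manifold. There we show that the exponents of [2] are optimal.

A first-order computation explains the gain. Suppose that the manifold is the graph of a small function $f$, and that the noise has density $q(w)$. Compared with the flat case, the data density changes by
$$-f\cdot\nabla q(w)+(w\cdot\Delta f)\,q(w).\tag{1.1}$$
Regression has only the first term. The second appears because normal spaces converge on the concave side of the manifold, and it reveals $f$ through two derivatives. For Gaussian $q$ the two terms cancel at one frequency. We show that for bounded noise they can always be separated by finitely many odd moments. We then recover $f$ by a Newton iteration built on a Green's function.

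Several ingredients have precedents. The link between curvature and moments in the normal spaces comes from principal curves [7, 12]. The exceptional role of the Gaussian law parallels Reiersøl's theorem on errors in variables [15]. Iterated refinement of coordinates is used in [2, 14], and Newton steps on fresh samples are classical [3].

Section 2 gives the models and the algorithm. The results are stated in Section 3 and proved in Section 4, with supporting lemmas in the appendices. Section 5 applies them to denoising.

## 2. Problem Setting and Algorithm Description

Fix integers $1\le d<D$ and $k\ge3$, and constants $\tau,L,\lambda>0$. Put $m=D-d$. Unless stated otherwise, the constants $c,C$ and those in $O(\cdot)$ depend only on these parameters. We write $B_r$ for the closed ball of radius $r$ about the origin, $\Pi_T$ for the orthogonal projection onto $T$, and $\mathcal D$ for the differential.

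### 2.1 Summary of manifold and sampling assumptions

Let $\mathcal C$ be the class of compact $d$-dimensional $C^k$ submanifolds $\mathcal M\subset B_1\subset\mathbb R^D$ without boundary that have reach at least $\tau$ and the following property. For each $y\in\mathcal M$, some map from the ball of radius $\tau/4$ in $T_y\mathcal M$ to $T_y\mathcal M^\perp$ has derivatives of orders $1,\dots,k$ bounded by $L$, and its graph, translated by $y$, lies in $\mathcal M$ and contains $\mathcal M\cap(y+B_{\tau/4})$.

We observe $n$ independent copies of $X$, drawn from one of two models with $\mathcal M\in\mathcal C$.

**Model S (symmetric noise).** Here $X=Y+\sigma\zeta$. The point $Y$ has an $L$-Lipschitz density on $\mathcal M$ with values in $[1/L,L]$. Given $Y=y$, the vector $\zeta$ has a law $Q_y$ on the unit ball of $T_y\mathcal M^\perp$, and:

1. $Q_y$ is invariant under $\zeta\mapsto-\zeta$;
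2. $\int\langle v,\zeta\rangle^2\,dQ_y\ge\lambda$ for every unit vector $v\in T_y\mathcal M^\perp$;
3. $W_1(Q_y,Q_{y'})\le L|y-y'|$, where $W_1$ is the Wasserstein distance in $\mathbb R^D$.

This includes uniform noise on normal balls or spheres, and truncated Gaussian noise with a position-dependent covariance.

**Model R (radial density).** Here $X$ has density $\gamma(\operatorname{dist}(x,\mathcal M)/\sigma)$, where $\gamma$ is non-increasing and vanishes on $[1,\infty)$. The model of [2] is the case of constant $\gamma$ on $[0,1)$.

The estimator may use the fixed parameters, $\sigma$, and which model holds. It does not know the density of $Y$, the laws $Q_y$, or $\gamma$.

Let $\mathcal M_\sigma$ be the closed $\sigma$-neighborhood of $\mathcal M$, and let $\pi$ be the projection onto $\mathcal M$. For estimates $\widehat{\mathcal M}$, $\hat T(\cdot)$ and $\hat p(\cdot)$, the losses are
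$$\mathcal L_H=d_H(\widehat{\mathcal M},\mathcal M),\qquad \mathcal L_T=\sup_{x\in\mathcal M_\sigma}\angle_{\max}\big(\hat T(x),T_{\pi(x)}\mathcal M\big),\qquad \mathcal L_P=\sup_{x\in\mathcal M_\sigma}|\hat p(x)-\pi(x)|.$$
Here $d_H$ is the Hausdorff distance and $\angle_{\max}$ is the largest principal angle.

For $j\in\{0,1\}$, the rates in Model S are
$$\rho_j=\begin{cases}\sigma^{1-j-d/2}\sqrt{\log(1/\sigma)/n},& d+2j\le3,\\[2pt] \log n/(\sigma\sqrt n),& d+2j=4,\\[2pt] \big(\log n/(n\sigma^2)\big)^{(k-j)/(2k+d-4)},& d+2j\ge5.\end{cases}$$
In Model R they are $\rho_j=(\sigma^2\log n/n)^{(k-j)/(2k+d)}$.

### 2.2 Algorithm description

The algorithm uses a length $\ell$ and a weight $\omega$:

- In Model S, $\ell=\max\{(\log n/(n\sigma^2))^{1/(2k+d-4)},\,n^{-3/10}\}$ and $\omega=\rho_0/(\sigma\rho_1)$.
- In Model R, $\ell=(\sigma^2\log n/n)^{1/(2k+d)}$ and $\omega=0$.

Put $\eta=\sigma^{1/4}$, $\varepsilon=\rho_0/\sigma$ and $\kappa=\lceil\log_2n\rceil$. Let $h_*$ be the power of two in $[\ell/\sigma,2\ell/\sigma)$.

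Split the sample into two initial blocks of size $n_0=\lfloor n/4\rfloor$, and blocks $t=1,\dots,\kappa$ of sizes $n_t=\lfloor n/(4(\kappa-t+1)^2)\rfloor$.

Fix a smooth radial kernel $K$ on $\mathbb R^d$, supported in $B_1$, with integral one and vanishing moments of orders $1,\dots,k-1$. Write $K_r=r^{-d}K(\cdot/r)$.

#### 2.2.1 Step 1: Initial coordinate systems and noise moments

Choose a maximal $3\sigma$-separated subset $\{x_i\}$ of the first initial block. Let $\bar x_i$ and $H_i$ be the mean and the leading $d$-dimensional principal subspace of the points of that block within $\sigma^{2/3}$ of $x_i$.

The $i$-th *chart* is a system of orthogonal coordinates $(u,v)\in\mathbb R^d\times\mathbb R^m$ along $H_i$ and $H_i^\perp$. Its center is $c_i=\bar x_i+\Pi_{H_i}(x_i-\bar x_i)$, and **its unit of length is $\sigma$**.

In each chart, use the second initial block $(u_l,v_l)_l$ to define
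$$\hat q(\chi)=\frac1{n_0\sigma^d}\sum_lK(u_l)\,\chi(v_l)\,\mathbf 1\{|v_l|\le2\}.$$
Fix an odd integer $s_0>4L^2/\lambda$. Let $\mathbf p(w)$ be the column of all monomials in $w\in\mathbb R^m$ of odd degree at most $s_0$. In Model S, define odd polynomial maps $\psi_0,\psi_1:\mathbb R^m\to\mathbb R^m$ by
$$\hat A=\hat q\big([\,\mathcal D\mathbf p\ \ \ \mathbf p\,w^T]\big),\qquad \binom{\psi_0}{\psi_1}=\hat A^{+}\mathbf p,$$
where $\hat A^+$ is the pseudo-inverse. These maps will separate the two terms of (1.1).

#### 2.2.2 Step 2: The iterated correction

In each chart we maintain a function $\tilde F$, initially zero, in the convex set
$$\mathcal F=\{F\in C^k(B_{14};\mathbb R^m):\ \|F\|_{C^3}\le\eta,\ \|\mathcal D^kF\|_\infty\le C_1\sigma^{k-1}\}.$$
The $C^3$ norm is the sum of the sup norms of orders $0,\dots,3$, and $C_1$ is fixed in Section 4.1.

For $F\in\mathcal F$, the normal spaces of its graph are parametrized by
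$$\Psi_F(u,w)=\big(u-\mathcal DF(u)^Tw,\ F(u)+w\big),\qquad (u,w)\in B_{14}\times B_3.$$
Since $\|\Psi_F-\mathrm{id}\|_{C^2}\le C\eta$, this is a $C^2$ diffeomorphism onto a set containing $B_{13}\times B_2$. For a function $\phi(u,w)$, put $[\phi]=\phi\circ\Psi_{\tilde F}^{-1}$ on $B_{10}\times B_2$, and $[\phi]=0$ elsewhere.

The function $K_{1/2}-K$ is radial with integral zero. By Newton's theorem, it equals $-\Delta g$ for a smooth radial $g$ supported in $B_1$. For a power of two $h<1$, put
$$G(u)=\sum_{h<r\le1}r^{2-d}g(u/r),$$
where $r$ runs over powers of two. Then $-\Delta G=K_h-K$.

For a positive definite matrix $S$, write $\chi^S(u)=(\det S)^{-1/2}\chi(S^{-1/2}u)$. A change of variables gives
$$-\operatorname{div}(S\nabla G^S)=K_h^S-K^S.\tag{2.1}$$

For $u_0\in B_7$, let
$$\Gamma(w)=\big(I+\mathcal D\tilde F^T\mathcal D\tilde F-w\cdot\mathcal D^2\tilde F\big)^{-1}\Big|_{u_0},\qquad S(w)=\tfrac12\big(\Gamma(w)+\Gamma(-w)\big).$$
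In Model S we use, for multi-indices $|\alpha|\le1$, the test functions
$$\phi^\alpha_{u_0}(u,w)=\psi_0(w)\,(\partial^\alpha K)(u_0-u)-\psi_1(w)\,(\partial^\alpha G^{S(w)})(u_0-u).$$
They are odd in $w$. In Model R we use only $\alpha=0$, with
$$\phi^0_{u_0}(u,w)=\frac{K_h(u_0-u)\,w}{\hat q(1)\det\mathcal D\Psi_{\tilde F}(u,w)}.$$

**Algorithm.** After Step 1, do the following for $t=1,\dots,\kappa$, with $h=h_t=\max(2^{-t},h_*)$.

1. *Correct.* In each chart and for each $u_0\in B_7$, compute
$$\hat F^\alpha(u_0)=\partial^\alpha\tilde F(u_0)+\frac1{n_t\sigma^d}\sum_{X\in\text{block }t}[\phi^\alpha_{u_0}](X).$$
Record the point $(u_0,\hat F^0(u_0))$. In Model S, also record the plane whose slopes are $\hat F^\alpha(u_0)$, $|\alpha|=1$.
2. *Refit.* Pool the records of all charts. In each chart, replace $\tilde F$ by an element of $\mathcal F$ that minimizes, to within $1/n$, the convex misfit
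$$\sup\Big\{|\tilde F(u)-v|+\omega\Big\|\Pi_{T^\perp}\tbinom{I}{\mathcal D\tilde F(u)}\Big\|\Big\}.$$
The supremum is over records with point $(u,v)\in B_{13}\times B_1$ and plane $T$.

**Output.** The set $\widehat{\mathcal M}$ is the union of the final graphs over $B_7$. Given $x$, take the chart with the nearest center and put $(\tilde u,\tilde w)=\Psi_{\tilde F}^{-1}(x)$. Then $\hat p(x)=(\tilde u,\tilde F(\tilde u))$, and $\hat T(x)$ is the tangent space of the graph there.

If $\Psi_{\tilde F}^{-1}(x)$ is undefined, return $x$ and any plane. An undefined correction is set to zero. Near-minimizers are chosen measurably from a countable $C^1$-dense subset of $\mathcal F$.

## 3. Main Results

Throughout, $\sigma\le\sigma_0$ and $n\ge\sigma^{-C_0}$. The small constant $\sigma_0$ and the large constant $C_0$ depend only on the fixed parameters. In particular, $\sigma$ may stay fixed as $n\to\infty$.

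**Theorem 3.1.** *For every distribution in Model S or Model R, with the corresponding rates,*
$$\mathbb E\,\mathcal L_H\le C\rho_0,\qquad \mathbb E\,\mathcal L_T\le C\rho_1,\qquad \mathbb E\,\mathcal L_P\le C\sigma\rho_1.$$

**Theorem 3.2.** *Suppose that $\tau$ and $\lambda$ are small enough and $L$ is large enough, in terms of $d,D,k$. In either model, the worst-case expected losses of any estimator are at least $c\rho_0$, $c\rho_1$ and $c\sigma\rho_1$, respectively. In Model S this holds even if $Y$ is uniform and the noise has a known isotropic law.*

Thus the rates are exact up to constants. In Model S, not knowing the noise costs nothing in the minimax order. For $d\ge3$ the risk even *decreases* as $\sigma$ grows within the stated range. If a single smooth manifold is wanted, one can replace $\widehat{\mathcal M}$ by a nearly closest member of $\mathcal C$ without changing the Hausdorff rate.

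Theorem 3.1 follows from one statement about each step. Suppose that $\mathcal M$ is the graph of $F\in\mathcal F$ in a chart. When $\pi(X)$ lies on this graph, write $\pi(X)=(U,F(U))$ and $X=\Psi_F(U,W)$. In Model S, write the law of $(U,W)$ on this event as $\sigma^d\,du\,q_u(dw)$. In Model R, put $\mu=\sigma^m\int_{\mathbb R^m}\gamma(|w|)\,dw$.

**Theorem 3.3 (Step 1).** *With probability at least $1-C/n$, the following hold.*

*(a) There are at most $C\sigma^{-d}$ charts, and every point of $\mathcal M$ is within $7\sigma$ of a center.*

*(b) In each chart, $\mathcal M\cap(B_{14}\times B_{14})$ is the graph of some $F\in\mathcal F$.*

*(c) In Model R, $\hat q(1)=\mu+O(\eta)$ and $c\le\mu\le C$. In Model S, the coefficients of $\psi_0,\psi_1$ are bounded by $C$, and for $u\in B_{12}$,*
$$\int\begin{pmatrix}\mathcal D\psi_0&\psi_0w^T\\ \mathcal D\psi_1&\psi_1w^T\end{pmatrix}q_u(dw)=I_{2m}+O(\eta).\tag{3.1}$$

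Write $f=F-\tilde F$. Norms of $f$ are taken over $B_{12}$. Let $e_t$ be the maximum over the charts of $\|f\|_\infty+\omega\|\mathcal Df\|_\infty$ after round $t$.

**Theorem 3.4 (Step 2).** *Condition on an outcome of Step 1 that satisfies (a)–(c). There is an event $\mathcal A$ of probability at least $1-1/n$ such that $\mathbb E[e_\kappa\mathbf 1_{\mathcal A}]\le C\varepsilon$.*

**Remark 3.5.** Centering cannot by itself identify the manifold, since a distribution can have several principal curves [7]. Neither can symmetry, so some condition beyond assumption 1 is needed.

To see this, take an integer $\nu$ and a small $\vartheta>0$, and define $a>0$ by $a^2=\sin2\vartheta/(\nu\sin2\nu\vartheta)$. The uniform law on the two curves $(e^{it},\pm ae^{i\nu t})$ in $\mathbb C^2$ arises by symmetric normal noise from the circle $(e^{it},0)$. It also arises from the curve $(\cos\vartheta\,e^{it},\,ia\sin\nu\vartheta\,e^{i\nu t})$ by adding $\pm(i\sin\vartheta\,e^{it},\,a\cos\nu\vartheta\,e^{i\nu t})$. This vector is normal by the choice of $a$. As $\vartheta\to0$, the second curve tends smoothly to the circle and the noise size tends to $1/\nu$.

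## 4. Proofs

### 4.1 Proof of Theorem 3.3

Put $Y=\pi(X)$ in both models. In Model R, the tube formula of Appendix A shows that $Y$ has density $\mu(1+O(\sigma))$ and that $\mathbb E[X-Y\mid Y]=O(\sigma^2)$. Since $c\le\operatorname{vol}\mathcal M\le C$, it follows that $c\le\mu\le C$.

*Population moments.* Fix $x\in\mathcal M_\sigma$, and put $y=\pi(x)$, $T=T_y\mathcal M$ and $r=\sigma^{2/3}$. Consider the events $E=\{|X-x|\le r\}$ and $E'=\{|Y-y|\le r\}$. Then $\mathbb P(E')\asymp r^d$. On $E\triangle E'$ we have $\big||Y-y|-r\big|\le2\sigma$, so $\mathbb P(E\triangle E')\le C(\sigma/r)\,\mathbb P(E')$.

On $E\cup E'$, the components of $X-y$ in $T$ and $T^\perp$ are $O(r)$ and $O(\sigma)$. Given $E'$, the law of $\Pi_T(Y-y)$ is within $O(r)$ in total variation of the uniform law on a disc of radius $r$. Also, $\Pi_{T^\perp}(Y-y)=O(r^2)$ and the noise has mean $O(\sigma^2)$. Passing from $E'$ to $E$ gives
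$$\Pi_T\,\mathbb E[X-y\mid E]=O(\sigma),\qquad \Pi_{T^\perp}\mathbb E[X-y\mid E]=O(\sigma^{4/3}),$$
$$\operatorname{Cov}(X\mid E)=r^2\Big(\frac{\Pi_T}{d+2}+O(\sigma^{1/3})\Big).$$

*The charts.* By the Vapnik–Chervonenkis inequality, with probability at least $1-1/n$ all empirical moments of order at most two over all balls are within $\sigma^{d+3}$ of their expectations. The estimates above then hold for the empirical mean and covariance around every $x_i$. With $y_i=\pi(x_i)$, the spectral gap gives $\|\Pi_{H_i}-\Pi_{T_{y_i}\mathcal M}\|\le C\sigma^{1/3}$. Hence
$$c_i-y_i=\Pi_{H_i^\perp}(\bar x_i-y_i)+\Pi_{H_i}(x_i-y_i)=O(\sigma^{4/3}).$$
By the inverse function theorem, in chart units $\mathcal M$ is the graph of a function with $\|F\|_{C^1}\le C\sigma^{1/3}$ and $\|\mathcal D^lF\|_\infty\le C_1\sigma^{l-1}$ for $2\le l\le k$. This fixes $C_1$ and proves (b).

The points $y_i$ are $\sigma$-separated, so there are at most $C\sigma^{-d}$ of them. Except with probability $C\sigma^{-d}e^{-cn\sigma^d}$, every point of $\mathcal M$ is within $\sigma$ of the projection of a sample in the first block. It is then within $5\sigma$ of some $x_i$, and within $6\sigma$ of $y_i$. This proves (a).

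*The moments.* In Model S, $q_u$ is the image of $Q_y$ under $(u',v')\mapsto v'$, multiplied by the density at $y=(u,F(u))$ and by $\det(I+\mathcal DF^T\mathcal DF)^{1/2}$. So $q_u$ is symmetric, it satisfies the hypotheses of Lemma B.1, and
$$\Big|\int\chi\,d(q_u-q_{u'})\Big|\le C\eta\,|u-u'|\,\|\chi\|_{C^1(B_1)}.\tag{4.1}$$
Since $X=(U,W)+O(\eta)$, each fixed polynomial $\chi$ satisfies $\mathbb E\,\hat q(\chi)=\int\chi\,dq_u+O(\eta)$ for all $u\in B_{12}$. In Model R, similarly, $\mathbb E\,\hat q(1)=\mu+O(\eta)$.

By Hoeffding's inequality, the finitely many moments used are within $\eta$ of their means in all charts, with probability at least $1-1/n$. In the notation of Lemma B.1, we get $\hat A=A(q_u)+O(\eta)$. That lemma gives $\|\hat A^+\|\le C$ and $\hat A^+A(q_u)=I+O(\eta)$, which is (3.1). ∎

### 4.2 Proof of Theorem 3.4

We use three lemmas, proved in Appendix C. In the first two, expectations are conditional on the earlier rounds, $h_*\le h\le1/2$, and $\|f\|_{C^1}\le h$ in every chart.

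**Lemma 4.1 (bias).** *For $u_0\in B_7$,*
$$|\mathbb E\hat F^0(u_0)-F(u_0)|\le C\big(\eta\|f\|_\infty+\log(2/h)\|f\|_{C^1}^2+\sigma^{k-1}h^k\big).$$
*In Model S, for $|\alpha|=1$,*
$$|\mathbb E\hat F^\alpha(u_0)-\partial^\alpha F(u_0)|\le C\big(\eta\|f\|_{C^1}+h^{-1}\|f\|_{C^1}^2+\sigma^{k-1}h^{k-1}\big).$$

**Lemma 4.2 (fluctuations).** *Fix $p_0\ge4d$ and let $|\alpha|=j$. The supremum of $|\hat F^\alpha-\mathbb E\hat F^\alpha|$ over all charts and all $u_0\in B_7$ has $L^{p_0}$ norm at most $C_{p_0}\sqrt{n/n_t}\;\sigma^{j-1}\rho_j$.*

**Lemma 4.3 (refitting).** *If $|\hat F^0-F|+\omega\sum_{|\alpha|=1}|\hat F^\alpha-\partial^\alpha F|\le e$ on $B_7$ in every chart, then $e_t\le C(e+1/n)$.*

Put $h_0=1$. Let $\mathcal A_t$ be the event that $e_l\le\eta h_l^{3/2}$ for all $l\le t$. The event $\mathcal A_0$ holds because $F\in\mathcal F$.

Assume $\mathcal A_{t-1}$, and write $e=e_{t-1}$ and $h=h_t$. Then $e\le\min(\eta,3\eta h^{3/2})$. Apply the interpolation inequality (A.1) with $l=3$ and $\varrho=(e/\eta)^{1/3}$. It gives $\|f\|_{C^1}\le C\eta^{1/3}e^{2/3}$, and therefore
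$$\|f\|_{C^1}\le C\eta h\le h,\qquad \|f\|_{C^1}^2\le C\eta h^{1/2}e.$$
So the lemmas apply, and the quadratic terms are absorbed:
$$\log(2/h)\|f\|_{C^1}^2+\omega h^{-1}\|f\|_{C^1}^2\le C\eta e.$$
By (A.3), the smoothing bias $\sigma^{k-1}(h^k+\omega h^{k-1})$ is at most $C\varepsilon$ if $h=h_*$. Otherwise it is at most $2\sigma^24^{-t}$.

Choose $\sigma_0$ so that the total coefficient $C\eta$ of $e$ is at most $1/8$. Since $\omega\rho_1\le\varepsilon$, the three lemmas give
$$e_t\le\tfrac18e_{t-1}+C\sigma^24^{-t}+C\varepsilon+\xi_t,\qquad \|\xi_t\|_{L^{p_0}}\le C_{p_0}(\kappa-t+1)\,\varepsilon,\tag{4.2}$$
where the norm is conditional on the earlier rounds.

By (A.3), the first three terms sum to at most $\frac34\eta h_t^{3/2}$. Since $\varepsilon\le n^{-c}h_*^{3/2}$, Markov's inequality gives
$$\mathbb P\big(\xi_t>\tfrac14\eta h_t^{3/2}\big)\le\big(C_{p_0}\eta^{-1}n^{-c}\log n\big)^{p_0}\le n^{-2},$$
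once $p_0$ and then $C_0$ are large enough. Thus $\mathcal A=\mathcal A_\kappa$ has probability at least $1-\kappa n^{-2}\ge1-1/n$.

Finally, multiply (4.2) by $\mathbf 1_{\mathcal A_{t-1}}$, take expectations and iterate:
$$\mathbb E[e_\kappa\mathbf 1_{\mathcal A}]\le8^{-\kappa}+C\sum_{t=1}^\kappa8^{t-\kappa}\big(4^{-t}+(\kappa-t+1)\varepsilon\big)\le C\varepsilon.\qquad∎$$

### 4.3 Proof of Theorem 3.1

The losses are always bounded by $C$. The exceptional events therefore contribute $O(1/n)$, which is negligible by (A.3). Outside them, Theorem 3.3(a) and (b) give $\mathcal L_H\le\sigma e_\kappa$. This proves the first bound.

A point $x\in\mathcal M_\sigma$ equals $\Psi_F(u,w)$ in its chart, with $|u|\le9$ and $|w|\le1$. Since $|\Psi_F-\Psi_{\tilde F}|\le\|f\|_{C^1}$ there, we have $|\tilde u-u|\le C\|f\|_{C^1}$. Hence $\mathcal L_T$ and $\mathcal L_P/\sigma$ are at most $C\max\|f\|_{C^1}$, with the maximum over charts.

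In Model S, $\|f\|_{C^1}\le e_\kappa/\omega$ and $\varepsilon/\omega=\rho_1$. In Model R, (A.1) gives $\|f\|_{C^1}\le C(e_\kappa/h_*+\sigma^{k-1}h_*^{k-1})$, and both $\varepsilon/h_*$ and $\sigma^{k-1}h_*^{k-1}$ are $O(\rho_1)$. Theorem 3.4 completes the proof. ∎

### 4.4 Proof of Theorem 3.2

This section uses the original units. Fix a smooth compact hypersurface $\mathcal M_0$ of $\mathbb R^{d+1}\subset\mathbb R^D$ that lies in $B_{1/2}$ and contains a flat disc in $\mathbb R^d\times\{0\}$. For a scalar function $f$ supported in the concentric disc of half the radius, let $\mathcal M_f$ be obtained by replacing the flat disc with the graph of $f$. For suitable $\tau,L,c_0$, all $\mathcal M_f$ with $\|f\|_{C^k}\le c_0$ belong to $\mathcal C$.

Let $p_f$ be the probability density proportional to
$$\bar p_f(x)=\sigma^{-m}\big(1-\operatorname{dist}(x,\mathcal M_f)/\sigma\big)_+^s\,J_f(x)^{-\iota}.$$
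Here $J_f$ is the Jacobian in the tube formula, and $s\ge2$ is an integer chosen below.

For $\iota=0$, this density belongs to Model R. For $\iota=1$, $Y$ is uniform and $\zeta$ has density proportional to $(1-|\zeta|)_+^s$ in the normal space. So $p_f$ then belongs to Model S, if $\lambda$ is small and $L$ is large.

**A divergence bound.** Put
$$\delta(u)=\sup_{|u'-u|\le\|\nabla f\|_\infty}\big(|f(u')|/\sigma+\iota\,\sigma|\mathcal D^2f(u')|\big).$$
Our perturbations will satisfy $\|\delta\|_\infty\le n^{-c_*}$, with $c_*>0$ depending only on $k$ and $d$. Choose $s$ so that $(2s-2)c_*\ge1$. All the densities are supported in the $2\sigma$-neighborhood $\mathcal T$ of $\mathcal M_0$, whose volume is of order $\sigma^m$.

Let $x=(u,v)\in\mathcal T$ lie over the disc. Its projection onto $\mathcal M_f$ has first coordinate $u'$ with $|u'-u|\le\|\nabla f\|_\infty$. Hence
$$\big|\operatorname{dist}(x,\mathcal M_f)-|v|\big|\le\sigma\delta(u),\qquad |J_f(x)^{-\iota}-1|\le C\delta(u).$$
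Away from the disc, $\bar p_f=\bar p_0$, and we set $\delta=0$. The normalizing constants are of order one and differ by $O(\int\delta)$. With $\delta'=\delta+\int\delta$ and $b=(\sigma^mp_0)^{1/s}\le C$, we obtain
$$\big|(\sigma^mp_f)^{1/s}-b\big|\le C\delta',\qquad\text{so}\qquad \sigma^m|p_f-p_0|\le C\big(b^{s-1}\delta'+\delta'^s\big).$$

Use the reference density $p_*=(1-1/n)\,p_0+n^{-1}\mathbf 1_{\mathcal T}/|\mathcal T|$. On $\mathcal T$ it satisfies $\sigma^mp_*\ge c(b^s+1/n)$ and $\sigma^m|p_*-p_0|\le C/n$. Therefore
$$\mathrm{KL}(p_f\|p_*)\le\int\frac{(p_f-p_*)^2}{p_*}\le C\sigma^{-m}\int_{\mathcal T}\Big(\delta'^2+n\delta'^{2s}+\frac1n\Big)\le C\Big(\int\delta^2\,du+\frac1n\Big).\tag{4.3}$$

**The hypotheses.** Fix $j\in\{0,1\}$ and a small constant $c_1$. Fix a smooth $\beta$ supported in $B_1$ with $\beta(0)=|\nabla\beta(0)|=1$. Place $N\asymp R^{-d}$ disjoint balls of radius $R$, with centers $u_i$, in the smaller disc. Put $f_i=f(\cdot-u_i)$, where $f$ and $R$ are as follows.

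- *Model S with $d+2j\le3$.* Take $R=\sigma$ and $f=c_1\rho_0\,\beta(\cdot/\sigma)$. Then
$$\int\delta^2\le Cc_1^2\rho_0^2\sigma^{d-2}=Cc_1^2\log(1/\sigma)/n.$$

- *Model S with $d+2j=4$.* Take $R=n^{-1/(8k)}$ and
$$f=\frac{c_1}{\sigma\sqrt n}\sum_{R^2\le r\le R}r^j\beta(\cdot/r),$$
summing over powers of two. Then $\sigma|\mathcal D^2f(u)|\le Cc_1n^{-1/2}(R^2+|u|)^{-d/2}$ and $|f|\le Cc_1\log n/(\sigma\sqrt n)$. Also $\|f\|_{C^k}\le Cn^{-1/4}/\sigma\le R^2$. Hence
$$\int\delta^2\le Cc_1^2\big(\log n+\sigma^{-4}R^d\log^2n\big)/n\le Cc_1^2\log n/n.$$

- *All other cases.* Take $R=\ell$ and $f=c_1\ell^k\beta(\cdot/\ell)$. Then $\int\delta^2$ is at most $Cc_1^2\sigma^2\ell^{2k+d-4}$ in Model S and $Cc_1^2\sigma^{-2}\ell^{2k+d}$ in Model R. Both equal $Cc_1^2\log n/n$.

In each case,
$$\|f\|_{C^k}\le c_0,\quad \|\nabla f\|_\infty\le R,\quad \|\delta\|_\infty\le n^{-c_*},\quad |\mathcal D^jf(0)|\ge cc_1\rho_j,\quad n\int\delta^2\le Cc_1^2\log N.$$
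Take $c_1$ and then $\sigma_0$ small. By (4.3) and Fano's inequality, every procedure for identifying $i$ errs with probability at least $1/2$ under some hypothesis.

**Separation.** Let $i'\ne i$. The manifold $\mathcal M_{f_{i'}}$ is flat over the $i$-th ball. So $y=(u_i,f(0))\in\mathcal M_{f_i}$ is at distance $|f(0)|$ from it. For $j=0$, this separates the manifolds by $c\rho_0$.

For $j=1$, move $y$ by $\sigma/2$ along the unit normal of $\mathcal M_{f_i}$ in $\mathbb R^{d+1}$. The resulting point lies in both tubes. Its two projections differ by at least $c\sigma|\nabla f(0)|$, and the tangent spaces there differ by at least $c|\nabla f(0)|$.

An estimate whose loss is less than half the separation identifies $i$. This proves all three bounds. ∎

## 5. An Application to Denoising

In Model S, the clean points are $Y_i=\pi(X_i)$. The loss $\mathcal L_P$ is a supremum over the tube, so it also controls the samples used to build the estimator:
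$$\mathbb E\max_{i\le n}|\hat p(X_i)-Y_i|\le C\sigma\rho_1.$$
For data near a curve, all $n$ clean points are thus recovered simultaneously with error $O\big(\sqrt{\sigma\log(1/\sigma)/n}\big)$, without knowing the noise law.

## 6. Conclusions

A manifold can be estimated at polynomial rates under unknown normal noise of fixed size. With symmetric noise, the geometry of the normal spaces makes the problem strictly easier than regression. With a radial density, the second term of (1.1) is absent and the regression rate is optimal. The latter statement concerns the whole of Model R. A particular profile with a sharp edge may allow faster rates.

The results require $k\ge3$ and $\sigma\le\sigma_0$, and the constants depend on $D$. We have not analyzed the running time of the convex refitting step. The case $k=2$ and noise comparable to the reach are not covered.

## Appendix A. Preliminaries

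**Reach and the tube formula** [8]. For $\sigma<\tau$, the map $(y,z)\mapsto y+z$ is a diffeomorphism from the normal vectors of length less than $\sigma$ onto the open tube. Its Jacobian is $J=\det(I-\mathrm{II}_z)=1+O(\sigma)$, where $\mathrm{II}_z$ is the shape operator. An open ball of radius at most $\tau$ that is tangent to $\mathcal M$ does not meet $\mathcal M$. A packing argument gives $c\le\operatorname{vol}\mathcal M\le C$ on $\mathcal C$.

**Interpolation.** On $B_{12}$, for $2\le l\le k$ and $0<\varrho\le1$,
$$\|\mathcal Df\|_\infty\le C\big(\varrho^{-1}\|f\|_\infty+\varrho^{l-1}\|\mathcal D^lf\|_\infty\big).\tag{A.1}$$

**Bernstein and Morrey.** Let $P_n$ be the empirical measure of $n$ samples from $P$. For $p\ge2$, Bernstein's inequality [4] gives
$$\|(P_n-P)\Phi\|_{L^p}\le C\big(\|\Phi\|_{L^2(P)}\sqrt{p/n}+\|\Phi\|_\infty\,p/n\big).$$
For $p\ge2d$ and $r\le1$, Morrey's inequality gives, with $C$ independent of $p$,
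$$\sup_{B_7}|\xi|\le Cr^{-d/p}\big(\|\xi\|_{L^p(B_7)}+r\|\nabla\xi\|_{L^p(B_7)}\big).\tag{A.2}$$

**Fano's inequality.** For laws $P_1,\dots,P_N$ and any reference law $P_*$, every test has maximal error probability at least $1-(\max_i\mathrm{KL}(P_i\|P_*)+\log2)/\log N$.

**The parameters.** Put $\theta=2-j-d/2$. For $C_0$ large, and some $c>0$ depending only on $k$ and $d$,
$$\omega\le1,\quad \ell\le\sigma/4,\quad \ell^{k-j}\le\rho_j,\quad n\ell^d\ge n^c,\quad \varepsilon\le n^{-c}h_*^{3/2},\quad 1/n\le\min(\rho_0,\sigma\rho_1).\tag{A.3}$$
These follow by comparing powers of $n$, as we now check.

In Model S, the entry $n^{-3/10}$ in $\ell$ is active only for $(d,k)=(1,3)$, and then $\ell^{k-j}\le n^{-3/5}$. Otherwise $\ell^{k-j}=\ell^\theta\sqrt{\log n/(n\sigma^2)}$. This equals $\rho_j$ when $\theta<0$, and is smaller when $\theta\ge0$.

For $d\le4$ in Model S, we have $\ell^{3/2}\ge n^{-9/20}$ and $\rho_0\le\log n/(\sigma\sqrt n)$. In all other cases $\rho_0=\ell^k$.

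Finally, in Model S, $\omega=1$ for $d=1$ and $\omega=\sqrt{\log(1/\sigma)}/\log n$ for $d=2$. For $d\ge3$, $\omega$ is at most a negative power of $n$.

## Appendix B. A Supporting Lemma for Step 1

**Lemma B.1.** *Let $q$ be a positive measure on $B_1\subset\mathbb R^m$ with mass at most $2L$ and $\int ww^Tdq\succeq\frac{\lambda}{2L}I$. Then $A(q)=\int[\,\mathcal D\mathbf p\ \ \ \mathbf p\,w^T]\,dq$ satisfies $|A(q)z|\ge c|z|$ for all $z\in\mathbb R^{2m}$.*

*Proof.* These measures form a weakly compact set on which $A$ is continuous. It therefore suffices to show that each $A(q)$ is injective. If $A(q)(a,b)=0$, then
$$\int\big(a\cdot\nabla\chi+(b\cdot w)\chi\big)\,dq=0$$
for every odd polynomial $\chi$ of degree at most $s_0$. The choice $\chi=b\cdot w$ gives $|b|\le(4L^2/\lambda)|a|$. The choice $\chi=(a\cdot w)^{s_0}$, together with $|w|\le1$, gives
$$s_0|a|^2\int(a\cdot w)^{s_0-1}dq\le|a||b|\int(a\cdot w)^{s_0-1}dq.$$
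If $a\ne0$, the integral is positive. Then $s_0|a|\le|b|$, contradicting the choice of $s_0$. Hence $a=b=0$. ∎

## Appendix C. Supporting Lemmas for Step 2

We work in chart units. The basic identity is that $\Psi_F$ is affine in $F$:
$$\Psi_F=\Psi_{\tilde F}+V,\qquad V(u,w)=\big(-\mathcal Df(u)^Tw,\ f(u)\big).\tag{C.1}$$
An observation in $B_{10}\times B_2$ has its projection on the graph of $F$, with $|U|\le11$. For such an observation, (C.1) gives
$$\Psi_{\tilde F}^{-1}(X)=(U,W)+O(\|f\|_{C^1}).\tag{C.2}$$

### C.1 Linearization at one scale

**Lemma C.1.** *In Model S, let $u_0\in B_7$ and $\|f\|_{C^1}\le r\le1$. Let $\phi(u,w)$ be smooth, odd in $w$, and zero for $|u-u_0|>2r$. Assume that $|\partial_u^a\partial_w^b\phi|\le r^{-|a|}$ for $|a|+|b|\le3$ and $|w|\le3$. Define*
$$\Lambda(\phi)=\iint\Big(\nabla_w\phi\cdot f+\operatorname{div}_u\big(S(w)\nabla_u\phi\big)\,w\cdot f\Big)\,q_{u_0}(dw)\,du.$$
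*Then*
$$\big|\sigma^{-d}\,\mathbb E[\phi](X)-\Lambda(\phi)\big|\le Cr^d\Big(\eta\min\{r^{-1}\|f\|_\infty,\|f\|_{C^1}\}+r^{-2}\|f\|_{C^1}^2\Big).$$

*Proof.* By (C.1),
$$\sigma^{-d}\,\mathbb E[\phi](X)=\int_{B_{11}}\int[\phi](\Psi_{\tilde F}+V)\,q_u(dw)\,du.$$
The function $[\phi]$ is $C^2$ on the slab $\mathbb R^d\times B_2$, with second derivatives $O(r^{-2})$. Expand it in $V$.

The term of order zero is $\phi(u,w)$. It integrates to zero because $q_u$ is symmetric. The remainder is $O(r^{-2}\|f\|_{C^1}^2)$ and vanishes unless $|u-u_0|\le Cr$. The linear term is
$$\iint\mathcal D\phi\;\mathbf J(u,w)\,V\,q_u(dw)\,du,\qquad \mathbf J=(\mathcal D\Psi_{\tilde F})^{-1}.$$

*Freezing the coefficients.* Put $\nu_u=\mathbf J(u,\cdot)q_u-\mathbf J(u_0,\cdot)q_{u_0}$. By (4.1) and $\|\tilde F\|_{C^3}\le\eta$, the map $u\mapsto\nu_u$ is $C\eta$-Lipschitz in the norm dual to $C^1(B_1)$. It vanishes at $u_0$.

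The contribution of $\nu_u$ to the linear term has the form $\int(R_0f+R_1\mathcal Df)\,du$. The coefficients $R_l$ are integrals against $\nu_u$ of first derivatives of $\phi$, possibly multiplied by a coordinate of $w$. They are therefore supported in $|u-u_0|\le2r$ and satisfy
$$|R_l|\le C\eta,\qquad \operatorname{Lip}(R_l)\le C\eta/r.$$
So this contribution is at most $C\eta r^d\|f\|_{C^1}$. After integration by parts, it is also at most $C\eta r^{d-1}\|f\|_\infty$.

*The frozen term.* We have
$$\mathcal D\Psi_{\tilde F}=\begin{pmatrix}I-w\cdot\mathcal D^2\tilde F&-\mathcal D\tilde F^T\\ \mathcal D\tilde F&I\end{pmatrix}.$$
By the Schur complement formula, $\mathbf J(u_0,w)=\operatorname{diag}(\Gamma(w),I)+E(w)$, where $E=O(\eta)$ has zero upper-left block. Each term involving $E$ contains at most one $u$-derivative, and its coefficients do not depend on $u$. That derivative can be moved onto either $\phi$ or $f$, which gives the same two bounds as before.

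What remains is
$$\iint\Big(\nabla_w\phi\cdot f-\nabla_u\phi^T\,\Gamma(w)\,\nabla_u(w\cdot f)\Big)\,q_{u_0}(dw)\,du.$$
Both $\nabla_u\phi$ and $w\cdot f$ are odd in $w$. So $\Gamma$ may be replaced by its even part $S$. Integration by parts then gives $\Lambda(\phi)$. ∎

### C.2 Proof of Lemma 4.1 in Model S

Let $|\alpha|=j$. The matrix $S(w)-I$ and its $w$-derivatives up to order three are $O(\eta)$. Decompose $G$ into its dyadic terms, and count the $\psi_0$ term at scale $r=1$. Each coordinate of $\phi^\alpha_{u_0}$ is then a sum over $h<r\le1$ of $Cr^{2-j-d}$ times a function allowed in Lemma C.1.

Summing that lemma over $r$ bounds $|\sigma^{-d}\mathbb E[\phi^\alpha_{u_0}](X)-\Lambda(\phi^\alpha_{u_0})|$ by
$$C\big(\eta\|f\|_\infty+\log(2/h)\|f\|_{C^1}^2\big)\quad(j=0),\qquad C\big(\eta\|f\|_{C^1}+h^{-1}\|f\|_{C^1}^2\big)\quad(j=1).$$

Put $\varphi=\partial^\alpha f$, and evaluate all convolutions at $u_0$. By (2.1),
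$$\begin{aligned}\Lambda(\phi^\alpha_{u_0})=\int\Big\{&\mathcal D\psi_0\,(K*\varphi)+\psi_0w^T\big(\operatorname{div}(S\nabla K)*\varphi\big)\\&-\mathcal D_w(\psi_1G^{S})*\varphi+\psi_1w^T\big((K_h^S-K^S)*\varphi\big)\Big\}\,q_{u_0}(dw).\end{aligned}$$
The term of $G$ at scale $r$ has $L^1$ norm $O(r^2)$. Hence, uniformly in $h$,
$$\|G\|_{L^1}\le C,\qquad \|G^S-G\|_{L^1}+\|\mathcal D_wG^{S(w)}\|_{L^1}\le C\eta.$$
Similarly, $\|K^S-K\|_{L^1}+\|\operatorname{div}(S\nabla K)-\Delta K\|_{L^1}\le C\eta$. The vanishing moments of $K$ give $K_h^S*\varphi=\varphi(u_0)+O(\sigma^{k-1}h^{k-j})$.

Now apply (3.1). Up to an error $O(\eta\|\varphi\|_\infty+\sigma^{k-1}h^{k-j})$, the four terms equal
$$K*\varphi,\qquad0,\qquad0,\qquad\varphi(u_0)-K*\varphi.$$
Their sum is $\varphi(u_0)=\partial^\alpha F(u_0)-\partial^\alpha\tilde F(u_0)$, as required. ∎

### C.3 Proof of Lemma 4.1 in Model R

The argument adapts the estimate for tilted slices in [2]. Put $\delta_u(w)=\operatorname{dist}(\Psi_{\tilde F}(u,w),\mathcal M)$. The determinant in $\phi^0_{u_0}$ cancels the change of variables, so
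$$\sigma^{-d}\,\mathbb E[\phi^0_{u_0}](X)=\frac{\sigma^m}{\hat q(1)}\int K_h(u_0-u)\int_{B_3}w\,\gamma(\delta_u(w))\,dw\,du.$$

Fix $u\in B_8$. The map $w\mapsto\Psi_{\tilde F}(u,w)$ is affine, and its linear part $E$ has singular values in $[1,1+\eta]$. Its image meets $\mathcal M$ at the solution of the contraction equation
$$w^*=F\big(u-\mathcal D\tilde F(u)^Tw^*\big)-\tilde F(u).$$
Thus $w^*=f(u)+O(\eta\|f\|_\infty)$. At this point, the image makes an angle $\vartheta\le C\|f\|_{C^1}$ with the normal space of $\mathcal M$.

Put $z=E(w-w^*)$, so that $|z|\le4$. Let $\nu$ be a unit normal at the intersection point that makes an angle at most $\vartheta$ with $z$. The open tangent ball of radius $10$ in direction $\nu$ misses $\mathcal M$. Hence
$$|z|\ge\delta_u(w)\ge10-|10\nu-z|\ge(1-C\vartheta^2)|z|.$$
For $0<t\le1$, the set $\{\delta_u<t\}$ therefore lies between the ellipsoid $\{|E(w-w^*)|<t\}$ and its dilation about $w^*$ by $1+C\vartheta^2$. It follows that
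$$\int_{\{\delta_u<t\}}w\,dw=|B_t|\Big(f(u)+O\big(\eta\|f\|_\infty+\|f\|_{C^1}^2\big)\Big).$$
The same holds for $\{\delta_u\le t\}$.

Since $\gamma$ is non-increasing, we may integrate this over its level sets. The expectation above becomes
$$\frac{\mu}{\hat q(1)}\Big(K_h*f(u_0)+O\big(\eta\|f\|_\infty+\|f\|_{C^1}^2\big)\Big).$$
Theorem 3.3(c) and the vanishing moments of $K$ finish the proof. ∎

### C.4 Proof of Lemma 4.2

Put $N=n_t\sigma^d$. Consider a family of functions $\Phi_{u_0}$ in each chart. Suppose that $|\Phi_{u_0}(X)|+r|\nabla_{u_0}\Phi_{u_0}(X)|$ has second moment at most $\sigma^dv^2$ and is bounded by $Cr^{-d/2}v$. Let $r\ge h_*$ and $2d\le p\le C\log n$. By (A.3), $Nr^d\ge p$.

Apply Bernstein's inequality at each $u_0$, then (A.2), and sum the $p$-th moments over the $O(\sigma^{-d})$ charts. This gives
$$\Big\|\sup_{\text{charts},\,u_0}\sigma^{-d}\big|(P_{n_t}-P)\Phi_{u_0}\big|\Big\|_{L^p}\le C(\sigma r)^{-d/p}\,v\sqrt{p/N}.\tag{C.3}$$

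Recall that $\theta=2-j-d/2$. In Model S, the scale-$r$ term of $[\phi^\alpha_{u_0}]$ is $O(r^{\theta-d/2})$, and so is $r$ times its $u_0$-gradient. Here we use that $S$ is $C^1$ in $u_0$, because $\tilde F\in C^3$. By (C.2), this term vanishes unless $|U-u_0|\le Cr$, an event of probability $O(\sigma^dr^d)$.

*Case $\theta>0$.* Then $\theta\ge1/2$. Apply (C.3) to each scale, with $v=Cr^\theta$ and $p=p_0+\log(1/\sigma)$. Since $(\sigma r)^{-d/p}\le Cr^{-1/4}$, the sum over scales is at most $C\sqrt{\log(1/\sigma)/N}$.

*Case $\theta\le0$.* The whole function, and $h$ times its $u_0$-gradient, are bounded by $C(h+|U-u_0|)^{\theta-d/2}$. Apply (C.3) with $r=h$ and $p=\log n$, so that $(\sigma h)^{-d/p}\le C$. We may take $v^2=C\log(2/h)$ if $\theta=0$, and $v=Ch^\theta$ if $\theta<0$. The resulting bounds are $C\log n/\sqrt N$ and $Ch_*^\theta\sqrt{\log n/N}$.

*Model R.* The same argument with $r=h$, $p=\log n$ and $v=Ch^{-d/2}$ gives $Ch_*^{-d/2}\sqrt{\log n/N}$.

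Substituting $h_*\asymp\ell/\sigma$ shows that each of these bounds is at most $C\sqrt{n/n_t}\,\sigma^{j-1}\rho_j$. ∎

### C.5 Proof of Lemma 4.3

The claim is trivial for $e>1/2$, since $F,\tilde F\in\mathcal F$. Assume $e\le1/2$.

Each record $(\hat y,T)$ has a partner $y\in\mathcal M$, namely $(u_0,F(u_0))$ in the chart that produced it. The pair satisfies $|\hat y-y|\le e$ and $\omega\|\Pi_T-\Pi_{T_y\mathcal M}\|\le Ce$. By Theorem 3.3(a), every $y\in\mathcal M$ is the partner of some record. Changes of chart are isometries, so these bounds hold in every chart.

Fix a chart. The partner of a record in $B_{13}\times B_1$ lies on the graph of $F$. Since $F$ and $\mathcal DF$ are $1$-Lipschitz, the misfit of $F$ is at most $Ce$. The new $\tilde F$ therefore has misfit at most $Ce+1/n$.

For a matrix $A$ with $\|A\|\le1$, the quantity $\|\Pi_{T^\perp}\binom IA\|$ is comparable to the distance between the projections onto $T$ and onto the graph of $A$. So at the first coordinate $u$ of each such record,
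$$|f(u)|+\omega\|\mathcal Df(u)\|\le C(e+1/n).$$
Every point of $B_{12}$ is within $e$ of such a $u$, and $f$ and $\mathcal Df$ are $1$-Lipschitz. The claim follows. ∎
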